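# Prismatic crystals and connections beyond crystalline prisms

Claude

*Autonomous unpublished manuscript*

## Contents

0. Introduction
1. Preliminaries
2. Envelopes and divided powers
3. Prismatic connections and cohomology
4. The range of the comparison
5. Frobenius structures

**Abstract**

Over a crystalline prism, Ogus identified prismatic crystals with $p$-connections on prismatic envelopes, and their cohomology with $p$-de Rham cohomology. We extend this to every bounded prism $(A,I)$, and to the absolute prismatic site. Once $I/p$ is adjoined to the coefficients, crystals are modules with an integrable, quasi-nilpotent $I$-connection, and the $I$-de Rham complex computes their cohomology. The comparison is integral, global, multiplicative and independent of coordinates. We show that its range is optimal: a coefficient algebra over $A$ admits such a description exactly when $p$ divides $I$ in it. For $F$-crystals of height at most $p-1$ on a transversal envelope, the connection recovers the crystal over the whole prism, and this bound is also optimal.

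# 0 Introduction

## 0.1 Background and motivation

Let $A$ be a crystalline prism, let $Y$ be a smooth formal $A$-scheme with a Frobenius lift, and let $X$ be a smooth closed subscheme of its reduction modulo $p$. Ogus [13, Theorems 6.2.3 and 6.3.5] proved that prismatic crystals on $X/A$ are the modules over the prismatic envelope of $X$ in $Y$ that carry a compatible integrable and quasi-nilpotent $p$-connection. He also proved that the $p$-de Rham complex computes their cohomology. He left open whether his methods reach other prisms.

Several later results bear on this question. Still over crystalline prisms, Wang [17] and Yu [18] need the Frobenius lift only modulo $p^2$, and Yu allows Koszul-regular immersions. Over a general prism $(A,I)$, Tian [15] and Bhatt–Lurie [4, Corollary 6.6] describe the crystals killed by $I$ by Higgs fields. Over prisms that receive a map from the $q$-de Rham prism, Morrow–Tsuji [12], Gros–Le Stum–Quirós [10] and Tsuji [16] use $q$-Higgs fields, which depend on coordinates and obey a twisted Leibniz rule. Bhatt [2, §5] reports on work with Heuer, Petrov and Vologodsky that identifies crystals over $\varphi$-crystalline prisms with $I$-connections on a lift, up to a twist by a gerbe. On the absolute site of $\mathcal O_K$, Liu [11] describes complexes with coefficients in $\mathcal O[[I/p]]$ by a Sen operator.

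Here we determine how far the theorem extends with ordinary, untwisted connections. Let $(A,I)$ be any bounded prism and $Y$ a smooth formal $\delta$-scheme over $A$. Let $X$ be a closed formal subscheme of $\overline Y=V(I)$ that has a prismatic envelope $\mathcal D$. Every smooth quasi-projective $X$ over $A/I$ has such an embedding. An *$I$-connection* is a map $M\to M\otimes I^{-1}\otimes\Omega^1_{Y/A}$ satisfying the usual Leibniz rule. A tilde denotes the result of adjoining $I/p$ to a ring. We prove three things.

1. Crystals of $\widetilde{\mathcal O}$-modules on $X/A$ are tensor equivalent to $\widetilde{\mathcal D}$-modules with integrable quasi-nilpotent $I$-connection, and their cohomology is computed by the $I$-de Rham complex (Theorems 3.1.2 and 3.2.1). The same holds on the absolute site. Ogus's theorem is the specialization $I=(p)$, $p/p=1$, and Hodge–Tate theory is the specialization $I/p=0$. In the relative case with $p$-torsion free coefficients, a Frobenius lift modulo $p^2$ suffices (Proposition 3.3.1).

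2. One would prefer not to adjoin $I/p$, but it is necessary. If $I\Lambda\not\subseteq p\Lambda$ for a coefficient algebra $\Lambda$, there is no such tensor equivalence even for $\mathbf G_m$. Nor is there a natural isomorphism of cohomologies, even if products are ignored (Theorem 4.1.1).

3. Suppose that $\mathcal D/I$ is $p$-torsion free. Then $F$-crystals of height at most $p-1$, with coefficients in $\mathcal O$ itself, are equivalent to Frobenius modules over $\mathcal D$ with a compatible connection over $\widetilde{\mathcal D}$. In height $h$ the descent datum has denominator at most $p^{\lfloor (h-1)/(p-1)\rfloor}$, and this is attained for every $h$ (Theorem 5.1.2 and Example 5.2.1).

## 0.2 Overview

Section 1 fixes notation. Section 2 shows that the prismatic envelope of a section becomes a divided power algebra when $I/p$ is adjoined. For crystalline prisms this is [13, Theorem 2.3.13]. For the self-product of the Breuil–Kisin prism, the embedding in such a divided power algebra is due to Du and Liu [7]. Section 3 deduces the comparison by the crystalline method of [1]. It also shows that the two Higgs fields which Ogus relates by his $\alpha$-transform are two members of one family.

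Section 4 proves optimality. The use of a Steenrod operation is suggested by the remark of Bhatt, Morrow and Scholze that the $q$-de Rham complex need not have a commutative model [5, Remark 7.8]. Section 5 treats $F$-crystals. It refines a Frobenius iteration that Du–Liu [7] and Du–Liu–Moon–Shimizu [8] use, with $p$ inverted, for Breuil–Kisin prisms.

## 0.3 A key example

Let $A=\mathbf Z_p[[q-1]]$, $\mu=q-1$ and $I=(\xi)$, where $\xi=(q^p-1)/\mu$. Let $Y=\mathbf G_m$ with $\phi(x)=x^p$. By [16], a crystal gives a quasi-nilpotent operator $\theta$ such that $\gamma=1+\mu\theta$ is semilinear for $x\mapsto q^px$. To obtain a derivation one wants to form

$$\mu^{-1}\log\gamma=\sum_{n\ge1}\frac{(-\mu)^{n-1}}{n}\,\theta^n .$$

The term $n=p$ requires $\mu^{p-1}/p$, or equivalently $\xi/p$. Once that element is present, all the coefficients are, and the series is an invertible change of variable. In general there is no $\gamma$ to start from, but the same condition governs the answer.

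# 1 Preliminaries

## 1.1 Notation and conventions

Prisms in our sites are bounded, and $I$ denotes the ideal of whichever prism is at hand. A prism $B$ is *transversal* if $B/I$ is $p$-torsion free. We work in either of two situations.

**(R)** $(A,I)$ is a bounded prism and $Y=Y_0$ is a smooth $(p,I)$-adic formal $\delta$-scheme over $A$.

**(A)** $A=W(k)$ with $k$ a perfect field, and $Y_0$ is a smooth $p$-adic formal $\delta$-scheme over $A$. We are given an invertible ideal $I\subset\mathcal O_{Y_0}$ with $p\in I+\phi(I)\mathcal O_{Y_0}$ and $\mathcal O_{Y_0}/I$ $p$-torsion free, and $Y$ is the completion of $Y_0$ along $I$.

Let $X$ be a closed formal subscheme of $\overline Y=V(I)$. We write $(X/A)_\Delta$ for its relative prismatic site in case (R) and its absolute site in case (A), with the flat topology. Let $\nu$ be the projection to the Zariski topos of $X$.

We assume that $X$ *has a prismatic envelope* in $Y$. This means that, for small affine opens $\operatorname{Spf}P\subset Y$, there is an initial object $D$ among the bounded prisms $B$ over $P$ for which $\operatorname{Spf}B/I\to\overline Y$ factors through $X$. The assumption holds if $X\subset\overline Y$ is Koszul-regular and $\mathcal O_X$ has bounded $p$-torsion [6, Example 7.9]. It holds for every $X$ if $I=(p)$ [13, Theorem 2.3.8]. The rings $D$ form a sheaf $\mathcal D$ on $X$.

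A *chart* is such an open, coming from $\operatorname{Spf}P_0\subset Y_0$, together with étale coordinates $x_1,\dots,x_n\in P_0$ and a generator $\xi$ of $I$. In case (R) we localize $A$ and take $\xi\in A$. Restricting the site to objects that lie over some chart does not change its topos.

**Lemma 1.1.1.** *If $B\in(X/A)_\Delta$ lies over a chart, the coproduct $B*D$ exists. It is $(p,I)$-completely faithfully flat over $B$, commutes with base change in $B$, and equals the coproduct $B*P$ in $(\overline Y/A)_\Delta$.*

*Proof.* Both coproducts classify $\delta$-maps from $P_0$ over $A$ that lift $P_0\to B/I$. The kernel of $B\hat\otimes_AP_0\to B/I$ is generated, near its zero locus, by $I$ and a relatively regular sequence $x_i-b_i$. By [6, Proposition 3.13], it has a prismatic envelope which is completely flat over $B$ and commutes with base change.

For faithfulness, let $B/(p,I)\to\kappa$ be a map to a perfect field. The resulting maps from $B$ and $P_0$ to $\kappa$ lift uniquely to $\delta$-maps into $W(\kappa)$. These define a map $B*D\to W(\kappa)$. □

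Let $D(k)$ be the coproduct of $k+1$ copies of $D$, and define $P(k)$ likewise. Let $p_1,p_2\colon D\to D(1)$ be the two maps and $c\colon D(1)\to D(2)=D(1)\hat\otimes_DD(1)$ the comultiplication. The lemma gives $D(k)=D\hat\otimes_PP(k)$.

By flat descent, a crystal killed by a power of $(p,I)$ is a sheaf with no higher cohomology on any object. Over a chart, it is the same as a $D$-module $M$, killed by that power, with a *coaction*: a counital, coassociative, $p_2$-semilinear map $M\to M\otimes_{D,p_1}D(1)$.

## 1.2 Dividing $I$ by $p$

For a prism $B$, let $\widetilde B$ be the $p$-adic completion of the universal $B$-algebra receiving a linear map from $I$ whose product with $p$ is the canonical map. If $I=(\xi)$, then

$$\widetilde B=\big(B[\lambda]/(p\lambda-\xi)\big)^\wedge .$$

We do not discard $p$-torsion. Thus $\widetilde B_m:=\widetilde B/p^m$ commutes with base change and defines a crystal of algebras $\widetilde{\mathcal O}_m$.

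Frobenius extends to $\widetilde B$ by

$$\phi(\lambda)=v:=\delta(\xi)+p^{p-1}\lambda^p .$$

The element $v$ is a unit, and $pv=\phi(\xi)$. Replacing $\xi$ by $a\xi$ replaces $v$ by $\phi(a)v$, so the extension is canonical.

**Lemma 1.2.1.** *If $(B,(\xi))$ is transversal, then $p$ and $\xi$ are nonzerodivisors in $\widetilde B$, the ring $B$ is a closed subring of $\widetilde B$, and $B\cap\xi^h\widetilde B=\xi^hB$ for all $h\geq0$.*

*Proof.* The sequence $(p,\xi)$ is regular, so $B[\lambda]/(p\lambda-\xi)$ and its completion are $p$-torsion free. Put $B_0=B/(p,\xi)$. The map $\operatorname{gr}_{(p,\xi)}B\to\operatorname{gr}_p\widetilde B$ is the injection

$$B_0[S,T]\to B_0[\lambda][S],\qquad T\mapsto\lambda S .$$

Hence $B\cap p^j\widetilde B=(p,\xi)^j$, and $B$ is closed because it is complete. The initial form $\lambda S$ of $\xi$ is a nonzerodivisor, so $\xi$ is one too. The map $\widetilde B\to B/\xi$ killing $\lambda$ gives the last assertion for $h=1$, and induction gives it in general. □

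## 1.3 $I$-connections

For a $P$-module $M$, put $M\{k\}=M\otimes I^k$ and $M\{*\}=\bigoplus_{k\in\mathbf Z}M\{k\}$. Let $\tau\in P\{-1\}$ be the element $1\in I^{-1}$. Then $\widetilde P\{*\}$ is obtained from $P\{*\}$ by adjoining an element $\pi=\lambda\otimes\xi^{-1}$ with $p\pi=\tau$, and completing in each degree.

The derivation $\partial_i=\partial/\partial x_i$ sends $I^k$ into $I^{k-1}$. It therefore defines a derivation $\partial_i'$ of $P\{*\}$ of degree $-1$, which kills $\tau$. We extend it by $\partial'_i\pi=0$ and put $d'=\sum\partial_i'\otimes dx_i$. The operator $\partial'^\alpha$ is divisible by $\alpha!$, because $\partial^\alpha/\alpha!$ sends $I^k$ into $I^{k-|\alpha|}$.

**Definition 1.3.1.** *An $I$-connection on a $\widetilde P_m$-module $M$ is an additive map $\nabla\colon M\to M\{-1\}\otimes\Omega^1_{Y/A}$ such that $\nabla(fs)=f\nabla s+s\otimes d'f$. Extend it to $M\{*\}$ by the same rule and write $\nabla=\sum\nabla_i\otimes dx_i$. It is integrable if the $\nabla_i$ commute. It is then quasi-nilpotent if each element is killed by all but finitely many $\nabla^\alpha$.*

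An integrable $I$-connection has an *$I$-de Rham complex*

$$\operatorname{DR}(M):\quad M\to M\{-1\}\otimes\Omega^1_{Y/A}\to M\{-2\}\otimes\Omega^2_{Y/A}\to\cdots,$$

with differential $s\otimes\omega\mapsto\nabla s\wedge\omega+\tau s\otimes d\omega$. In case (R), trivializing $I$ by $\xi$ turns $d'$ into $\xi d$, and these definitions make sense over $P\otimes_A\Lambda$ for any $A$-algebra $\Lambda$. For $\xi=p$ they give the $p$-connections and $p$-de Rham complexes of [13].

Let $\zeta$ be the $\phi$-semilinear endomorphism of $\Omega^1_{Y/A}$ with $\zeta(df)=f^{p-1}df+d\delta(f)$. Define a $\phi$-semilinear endomorphism $\psi$ of $\widetilde P\{-1\}\otimes\Omega^1_{Y/A}$ by

$$\psi(\xi^{-1}\otimes\omega)=v^{-1}\pi\otimes\zeta(\omega).$$

It does not depend on $\xi$. It extends semilinearly to coefficients in $\widetilde D$.

# 2 Envelopes and divided powers

## 2.1 The envelope of a section

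**Proposition 2.1.1.** *Let $(B,(\xi))$ be a transversal prism, and let $Q$ be a $\delta$-algebra over $B$ which is the $(p,\xi)$-completion of an étale $B[y_1,\dots,y_n]$-algebra. Let $\sigma\colon Q\to B$ be a $B$-algebra map with $\sigma(y_i)=0$ and $\sigma(\delta y_i)=pc_i$, where $c_i\in B$. Let $C$ be the prismatic envelope of $(\xi,\ker\sigma)$, and put $\eta_i=y_i/\xi$.*

*Then $\widetilde C$ is the $p$-completed divided power polynomial algebra $K=\widetilde B\langle\eta_1,\dots,\eta_n\rangle^\wedge$. If all $c_i$ vanish, its augmentation ideal $K^+$ satisfies $\phi(K^+)\subseteq\xi K^+$.*

*Proof.* We first construct a map $C\to K$. Taylor's formula defines a $B$-algebra map $j\colon Q\to K$ with $j(y_i)=\xi\eta_i$ and $j(f)-\sigma(f)\in\xi K^+$. We have

$$j(\phi y_i)=\xi^p\eta_i^p+p\,j(\delta y_i)=p(pc_i+\xi z_i),$$

where $z_i\in K^+$ is congruent modulo $p$ to a linear form in $\eta$. Put $w_i=v^{-1}(c_i+\lambda z_i)$, and extend $\phi$ from $\widetilde B$ to $K$ by

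$$\phi(\eta_i)=pw_i,\qquad\phi(\eta^{[\alpha]})=\frac{p^{|\alpha|}}{\alpha!}\,w^\alpha .\tag{2.1.1}$$

The maps $\phi j$ and $j\phi$ agree on $B[y]$ and agree modulo $p$, so they are equal by étaleness. If the $c_i$ vanish, then $\phi(\eta^{[\alpha]})=\xi^{|\alpha|}(v^{-1}z)^{[\alpha]}$, which gives $\phi(K^+)\subseteq\xi K^+$.

The endomorphism $\phi$ does not lift the Frobenius of $K/p$. Consider instead the subring

$$K'=B+pK+K^+ .$$

It contains $v^{\pm1}$, the $w_i$ and $\phi(\widetilde B)$. By (2.1.1), $\phi(K^+)\subseteq pK'$, so $\phi(K)\subseteq K'$. It follows that $\phi(g)-g^p\in pK'$ for $g$ in each of $B$, $pK$ and $K^+$. Hence $K'$ is a $\delta$-ring. It is $\xi$-torsion free and closed in $K$, and its $(p,\xi)$-adic topology is the induced one, so it is a prism over $B$. Since $j(\ker\sigma)\subseteq\xi K'$, the map $j$ extends to a $\delta$-map $C\to K'$. This gives $\widetilde C\to K$. Both rings are $p$-complete and $K$ is $p$-torsion free, so it suffices to prove bijectivity modulo $p$. We use the monomials

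$$\prod_{i,k}\delta^k(\eta_i)^{a_{ik}},\qquad 0\le a_{ik}<p. \tag{2.1.2}$$

*They map to a basis of $K/p$.* Let $F_N\subset K$ consist of the elements whose reduction modulo $p$ has degree at most $N$ in $\eta$. Since $w_i\in F_1$, we have $\phi(g)/p\in F_N$ for $g\in K^+\cap F_N$. Since $\phi(K)\subseteq F_0$, we have $\delta(a)\in F_0$ for $a\in B+pK$. The addition formula for $\delta$ now gives

$$\delta(a+g)\equiv g^{[p]}\pmod{F_{(p-1)N}}.$$

Moreover $g^{[b]}\in F_{bN}$ for all $b$. By induction, $\delta^k(\eta_i)$ is congruent modulo $F_{p^k-1}$ to a unit multiple of $\eta_i^{[p^k]}$. So the monomials (2.1.2) are related to the basis $\eta^{[\alpha]}$ by a triangular matrix with unit diagonal.

*They span $\widetilde C/p$.* Put $B_0=B/(p,\xi)$ and $C_0=C/(p,\xi)$, so that $\widetilde C/p=C_0[\lambda]$. By the construction in [6, Proposition 3.13], the $\delta^k(\eta_i)$ generate $C_0$ over $B_0$. It is enough to show that their $p$th powers come from $B_0$.

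Let $r\colon C\to W(C_0)$ be the $\delta$-map lifting the projection. Its restriction to $Q$ factors through $W(B_0)$. Thus $r(\xi)=V(u)$ and $r(y_i)=V(b_i)$ with $u,b_i\in W(B_0)$, and $u$ is a unit because $\delta(\xi)$ is. From

$$V(b_i)=V(u)\,r(\eta_i)=V\big(u\,r(\phi\eta_i)\big)$$

we see that $r(\phi\eta_i)$ comes from $W(B_0)$. So does $r(\phi\delta^k\eta_i)=\delta^kr(\phi\eta_i)$, whose initial component is $(\delta^k\eta_i)^p$. □

## 2.2 The prismatic groupoid

Fix a chart, and view $P(1)$ as a $P$-algebra through $p_1$. Let $J\subset P(1)$ and $K^+\subset\widetilde P(1)$ be the ideals of the diagonal. Put $y_i=p_2x_i-p_1x_i$ and $e_i=y_i/\tau\in P(1)\{1\}$.

**Proposition 2.2.1.** *There are elements $e^{[\alpha]}\in\widetilde P(1)\{|\alpha|\}$ with the following properties.*

*(1) They identify $\widetilde P(1)_m\{*\}$, for every $m$, with the augmented divided power polynomial algebra on $e_1,\dots,e_n$ over $\widetilde P_m\{*\}$. Also $\phi(K^+)\subseteq\xi K^+$.*

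*(2) For $f\in\widetilde P\{*\}$,*

$$p_2(f)=\sum_\alpha\partial'^\alpha(f)\,e^{[\alpha]},\qquad c(e^{[\alpha]})=\sum_{\beta+\gamma=\alpha}e^{[\beta]}\otimes e^{[\gamma]} .$$

*(3) Let $\ell\colon\widetilde P(1)\to\widetilde P\{-1\}\otimes\Omega^1_{Y/A}$ be the continuous linear map that takes the linear term in $e$ and replaces $e_i$ by $dx_i$. Then*

$$\ell\Big(\frac{p_2f-p_1f}{\xi}\Big)=\xi^{-1}\otimes df\quad(f\in P),\qquad\ell(\delta g)=\psi(\ell g)\quad(g\in J).$$

*The map $\ell$ is independent of all choices and natural in $Y$.*

*Proof.* Suppose first that $P$ is transversal. Apply Proposition 2.1.1 with $B=P$, $Q=P\hat\otimes_AP_0$ and $\sigma$ the multiplication map. This gives (1), with $e^{[\alpha]}=e^\alpha/\alpha!$.

The prisms $P(k)$ are transversal by flatness, so $p$ and $\tau$ are nonzerodivisors in $\widetilde P(k)\{*\}$. The two sides of the first formula of (2) are ring homomorphisms that fix $\tau$. They agree on $P$ by Taylor's formula, hence everywhere. The second formula follows from $c(y_i)=y_i\otimes1+1\otimes y_i$.

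The first identity of (3) follows from (2). For the second, $\ell\phi$ and $p\psi\ell$ are $\phi$-semilinear derivations along the diagonal. After multiplication by $\phi(\xi)=pv$, both take the value $p\tau\otimes\zeta(dx_i)$ on $y_i/\xi$. Hence $\ell\phi=p\psi\ell$. For $g\in J$ we have $\ell(g^p)=0$, so $p\ell(\delta g)=p\psi(\ell g)$, and we may cancel $p$.

If $P$ is not transversal we are in case (R). Take the free $\delta$-ring on variables $t_a$ for $a\in A$, invert $\delta(t_\xi)$, and complete along $(p,t_\xi)$. This gives a transversal prism $A'$ surjecting onto $A$. Étale algebras lift along surjections [14, Tag 04D1], so $P$ lifts to a completed étale $A'[x]$-algebra $P'$. Lifts of the elements $\delta(x_i)$ determine, by étaleness, a $\delta$-structure on $P'$ compatible with that of $P$. Now $P(k)=P'(k)\hat\otimes_{A'}A$, and (1), (2) and the identities of (3) pass to this quotient.

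Finally, $P(1)$ is topologically generated over $P$ by the elements $\delta^k(y_i/\xi)$ of $J$. Since $\ell$ is a derivation, the identities of (3) determine it. They are intrinsic and are preserved by $\delta$-morphisms. □

# 3 Prismatic connections and cohomology

## 3.1 Prismatic crystals

Extend $\ell$ linearly to $\widetilde D(1)=\widetilde D\hat\otimes_{\widetilde P}\widetilde P(1)$. Then $d':=\ell\circ p_2$ is a derivation of $\widetilde D\{*\}$ extending the one on $\widetilde P\{*\}$. Let $h\in P$ lie in the ideal of $X$, so that $h/\tau\in D\{1\}$, and let $f\in D$. Proposition 2.2.1(3) and the addition formula for $\delta$ give

$$d'(h/\tau)=dh,\qquad d'(\delta f)=\psi(d'f)-f^{p-1}d'f .\tag{3.1.1}$$

For a regular immersion, these formulas determine $d'$.

**Definition 3.1.1.** *$\operatorname{MIC}_m(X/Y/A)$ is the category of quasi-coherent $\widetilde{\mathcal D}_m$-modules with an integrable quasi-nilpotent $I$-connection which satisfies the Leibniz rule for the derivation $d'$ of $\widetilde{\mathcal D}_m$.*

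Here quasi-coherence is over $\mathcal O_Y$. If $E$ is a crystal of $\widetilde{\mathcal O}_m$-modules and $\theta$ is the coaction on $M=E(D)$, put $\nabla=(1\otimes\ell)\theta$. Since $\ell$ is canonical, these maps glue.

**Theorem 3.1.2.** *In either situation (R) or (A), the functor $E\mapsto(E(\mathcal D),\nabla)$ is an equivalence of tensor categories from crystals of $\widetilde{\mathcal O}_m$-modules on $(X/A)_\Delta$ to $\operatorname{MIC}_m(X/Y/A)$. It is natural in $(X,Y)$.*

*Proof.* Both sides are Zariski stacks, so we work on a chart. A coaction on $M$ extends to $M\{*\}$, because $p_1^*I=p_2^*I$. It is then given by finite sums

$$\theta(s)=\sum_\alpha\theta_\alpha(s)\otimes e^{[\alpha]},$$

with $\theta_\alpha$ of degree $-|\alpha|$. By Proposition 2.2.1(2), the counit and coassociativity conditions say that $\theta_0=1$ and $\theta_\beta\theta_\gamma=\theta_{\beta+\gamma}$. Equivalently, the $\nabla_i$ commute and $\theta_\alpha=\nabla^\alpha$. Finiteness of the sums is quasi-nilpotence.

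In particular, $p_2$ on $\widetilde D_m$ is the Taylor series of $d'$. Semilinearity of $\theta$ therefore means that

$$\nabla^\alpha(fs)=\sum_{\beta+\gamma=\alpha}\binom\alpha\beta\,\partial'^\beta(f)\,\nabla^\gamma(s)$$

for all $\alpha$. This is equivalent to the case $|\alpha|=1$, which is the Leibniz rule. So coactions correspond bijectively to the connections of Definition 3.1.1, with the same morphisms. This also shows that quasi-nilpotence does not depend on the coordinates. Tensor products and pullbacks are respected because $\ell$ is a natural derivation. □

## 3.2 The Poincaré lemma

**Theorem 3.2.1.** *For every crystal $E$ of $\widetilde{\mathcal O}_m$-modules there is an isomorphism*

$$R\nu_*E\simeq\operatorname{DR}(E(\mathcal D)),$$

*natural in $E$ and in $(X,Y)$, and compatible with products.*

*Proof.* Put $\mathcal C^k(E)(B)=E(B*D(k))$. This does not depend on the chart over which $B$ lies. By Lemma 1.1.1 and flat descent, each $\mathcal C^k(E)$ is a crystal, and $E(B)\to\mathcal C^\bullet(E)(B)$ is a resolution for every $B$.

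Over a chart, $\mathcal C^k(E)$ is the direct image of $E$ from the site localized at $D(k)$. The higher direct images vanish, because $E$ is acyclic on each $B*D(k)$. So the cohomology of $\mathcal C^k(E)$ over the chart is $N:=E(D(k))$, placed in degree zero. Thus $R\nu_*E\simeq\nu_*\mathcal C^\bullet(E)$.

Now consider the maps

$$\nu_*\mathcal C^\bullet(E)\longrightarrow\operatorname{Tot}\operatorname{DR}\big(\mathcal C^\bullet(E)(\mathcal D)\big)\longleftarrow\operatorname{DR}(E(\mathcal D)).\tag{3.2.1}$$

The second is a quasi-isomorphism by the resolution above. For the first, observe that $\mathcal C^k(E)(D)=N\otimes_{D,p_1}D(1)$, with coaction $1\otimes c$. By Proposition 2.2.1, the corresponding graded module is $N\{*\}\langle e_1,\dots,e_n\rangle$, with $\nabla_i=\partial/\partial e_i$. Giving $dx_i$ degree one, its $I$-de Rham complex is the degree zero part of a divided power de Rham complex. It resolves $N$ by the divided power Poincaré lemma [1, §6].

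All these maps are natural and multiplicative. □

Taking inverse systems over $m$ gives both theorems for $p$-complete crystals.

**Corollary 3.2.2.** *In case (R), let $\Lambda$ be an $\widetilde A$-algebra. Theorems 3.1.2 and 3.2.1 hold for crystals of $\mathcal O\otimes_A\Lambda/p^m$-modules and $\Lambda$-linear $I$-connections over $\mathcal D\otimes_A\Lambda/p^m$.*

*Proof.* We have $\widetilde{\mathcal O}_m=\mathcal O\otimes_A\widetilde A_m$. On each side, the objects in question are the earlier ones with an action of the $\widetilde A$-algebra $\Lambda$. □

For $\xi=p$, $\Lambda=A$ and $\lambda=1$, this is Ogus's theorem. For $\Lambda=A/I$ and $\lambda=0$, it computes the Hodge–Tate cohomology of an embedded $X$ by a global Higgs complex.

## 3.3 Frobenius lifts modulo $p^2$

The following variant extends the comparison theorem of Yu [18] to all prisms.

**Proposition 3.3.1.** *In case (R), suppose only that $Y$ is covered by opens with $\delta$-structures $\delta_a$ which agree modulo $p$ on overlaps, and that $X$ has an envelope $\mathcal D_a$ for each. Let $\Lambda$ be a $p$-complete, $p$-torsion free $\widetilde A$-algebra. Then the sheaves $\mathcal D_a\otimes_A\Lambda/p^m$ glue canonically, together with their connections, and Corollary 3.2.2 remains true.*

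*Proof.* On a chart in an overlap, let $P_{ab}=(P,\delta_a)*(P,\delta_b)$. Here $\sigma(\delta y_i)=\delta_b(x_i)-\delta_a(x_i)$ is divisible by $p$, and we can preserve this condition when lifting to a transversal prism. Proposition 2.1.1 then identifies $P_{ab}\hat\otimes_A\Lambda$ with $(P\hat\otimes_A\Lambda)\langle\eta\rangle^\wedge$.

These rings are $p$-torsion free, so the identifications are determined by $\eta$ and satisfy the formulas of Proposition 2.2.1(2). Thus they respect $p_1$, $p_2$ and composition as $a,b$ vary. The augmentation $\rho_{ab}$ is the unique continuous $P\hat\otimes_A\Lambda$-algebra retraction killing every $(p_2f-p_1f)/\xi$, so it does not depend on coordinates.

For a crystal $E$ we have

$$E(D_a)\otimes_PP_{ab}=E(D_a*D_b)=P_{ab}\otimes_PE(D_b).$$

Base change along $\rho_{ab}$ gives isomorphisms $E(D_a)\cong E(D_b)$. By compatibility with composition, they are transitive and respect the coactions. They also respect tensor products. Hence the algebras and the local equivalences glue.

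The complex $\mathcal C^\bullet(E)$ is the standard resolution attached to the functor $E\mapsto E(D_a)$ and its right adjoint, so it glues too. The maps (3.2.1) are then globally defined, and they are quasi-isomorphisms locally. □

## 3.4 Diffraction

Let $A$ be crystalline, with $\xi=p$, and let $X$ be smooth. Then $\widetilde A/p=(A/p)[\lambda]$, so there is a Higgs field $d'_\lambda$ on $\mathcal D/p$ for *every* value of $\lambda$. The field $d'_1$ is the reduction of Ogus's $p$-connection. At $\lambda=0$ the term $\psi(d'f)$ vanishes, and (3.1.1) reads

$$d_0'(h/p)=dh,\qquad d_0'(\delta f)=-f^{p-1}d_0'f .$$

These conditions characterize the field $\nabla'$ of [13, Theorems 3.1.1 and 3.3.3], which is the $\alpha$-transform of $d_1'$. In [13, Theorem 5.4.3] the two Higgs complexes are compared indirectly in the derived category. Diagram (3.2.1) connects both to the same Čech–Alexander complex by explicit multiplicative maps.

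The absolute case lifts this picture to mixed characteristic. Let $X$ be smooth over $W=W(k)$ and closed in a smooth formal $\delta$-scheme $Z$. Take $Y_0=Z\times\mathbf A^1$, with $\phi(u)=u^p$ and $\xi=u-p$, and set $\lambda=0$. By (3.1.1), the components of $d'$ along $Z$ make

$$(\mathcal D/I)\{-\bullet\}\otimes\Omega^\bullet_{Z/W}$$

the commutative differential graded algebra that computes Hodge–Tate cohomology relative to $W[[u]]$. The remaining component gives a derivation $\Theta=(\xi/\tau)\nabla_u$ of this algebra, which commutes with the differential by integrability. It satisfies $\Theta(\delta f)=-f^{p-1}\Theta f$, and $\Theta(h/\xi)=-h/\xi$ for $h$ in the ideal of $X$ in $Z$. Hence $-\Theta$ reduces modulo $p$ to the Sen operator of [13, Theorem 3.3.3].

# 4 The range of the comparison

## 4.1 The criterion

In this section we are in case (R) and $X=\overline Y$. Tensor functors are additive and symmetric monoidal.

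**Theorem 4.1.1.** *Let $(A,I)$ be a bounded prism and let $\Lambda$ be an $A$-algebra in which $(p,I)$ is nilpotent. The following are equivalent.*

*(1) $I\Lambda\subseteq p\Lambda$.*

*(2) For $Y=\mathbf G_m$ with $\phi(x)=x^p$, there is an exact, fully faithful tensor functor from crystals of $\mathcal O\otimes_A\Lambda$-modules on $\overline Y/A$ to quasi-coherent $\mathcal O_Y\otimes_A\Lambda$-modules with $I$-connection.*

*(3) For quasi-compact separated smooth formal $\delta$-schemes $Y/A$, there are isomorphisms in the derived category of $\Lambda$-modules*

$$R\Gamma_\Delta(\overline Y/A)\otimes^L_A\Lambda\simeq R\Gamma\big(Y,\operatorname{DR}(\mathcal O_Y\otimes_A\Lambda)\big)$$

*which commute with pullback along $\delta$-morphisms.*

**Corollary 4.1.2.** *Condition (2), or condition (3), holds for all such $\Lambda$ if and only if $I=(p)$.*

*Proof.* Taking $\Lambda=A/(p,I^2)$ gives $I\subseteq(p)+I^2$. Then $I\subseteq(p)$ by Nakayama's lemma, and $I=(p)$ by [6, Lemma 2.24]. The converse is immediate. □

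We make no such claim for an individual $Y$ in case (A). For $\mathcal O_K$, Liu [11] obtains a Sen operator on some thickenings of the Hodge–Tate locus where $p$ does not divide $I$.

## 4.2 Proof of the criterion

For an $A$-module $N$ killed by a power of $(p,I)$, the natural map

$$R\Gamma_\Delta(\overline Y/A)\otimes^L_AN\to R\Gamma\big((\overline Y/A)_\Delta,\mathcal O\otimes_AN\big)$$

is an isomorphism. Indeed, both sides are exact in $N$, since the $P(k)$ are completely flat over $A$. So we may assume that $IN=0$, and then Corollary 3.2.2 with $\lambda=0$ identifies both sides with Hodge cohomology with coefficients in $N$.

If (1) holds, projectivity of $I$ lets us make $\Lambda$ an $\widetilde A$-algebra. Corollary 3.2.2 then gives (2) and (3).

Conditions (2) and (3) pass from $\Lambda$ to $\Lambda/p$. It remains to show that both fail when $p\Lambda=0$ and $I\Lambda\neq0$. Let $\operatorname{Fr}$ be the map on cohomology induced by the $p$th power map of $\mathcal O\otimes_A\Lambda$. We use the known calculation [3, §§2.5 and 9.1]

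$$R\Gamma_\Delta(\mathbf P^1/A)=A\oplus H[-2],$$

where $H$ is invertible and $\phi(H)$ generates $IH$. It provides a class $x\in H\otimes_A\Lambda$ with $\operatorname{Fr}(x)\ne0$.

*Failure of (2).* The affine line has no $H^2$. By the Mayer–Vietoris sequence, $x$ is therefore the boundary of a class $b$ in $H^1$ of $\mathbf G_m$, and $\operatorname{Fr}(b)\ne0$. Let

$$0\to\mathbf 1\to V\to\mathbf 1\to0$$

be the extension of crystals with class $b$. Let $V^{(1)}$ be the image of the map from the invariants to the coinvariants of the symmetric group acting on $V^{\otimes p}$. On underlying modules, this is the span of the $p$th powers in $\operatorname{Sym}^pV$. It is an extension of $\mathbf 1$ by $\mathbf 1$ with class $\operatorname{Fr}(b)$, so it does not split.

An exact tensor functor commutes with this construction. But for any extension of $\mathbf 1$ by $\mathbf 1$ among modules with $I$-connection on $\mathbf G_m$, the construction gives a split extension: if $s$ lifts $1$, then $s^p$ is horizontal. This contradicts full faithfulness.

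*Failure of (3).* Let $G=\mathbf Z/p$ permute cyclically the factors of $Z=(\mathbf P^1)^p$ and of $(\mathbf A^4)^p$. Let $U\subset(\mathbf A^4)^p$ be the complement of the diagonal; $G$ acts freely on it. Raising coordinates to the $p$th power makes these spaces, and $T=(Z\times U)/G$, smooth formal $\delta$-schemes. Consider the $\delta$-morphisms

$$f\colon\mathbf P^1\times U/G\to T,\qquad g\colon\big(\{0\}^p\times U/G\big)\sqcup\big(\{0\}\times(\mathbf P^1)^{p-1}\times U\big)\to T,$$

where $f$ is induced by the diagonal. We show that $\ker g^*\subseteq\ker f^*$ in $I$-de Rham cohomology but not in prismatic cohomology. This contradicts (3).

Let $\mathcal H$ denote either theory, and write $\mathcal H(\mathbf P^1)=\Lambda\oplus L$, where $L$ is the fibre of restriction to $0$. The Künneth formula and étale descent give

$$\mathcal H(T)=\mathcal H(U/G)\ \oplus\ \bigoplus_SL^{\otimes S}\otimes\mathcal H(U)\ \oplus\ \big(L^{\otimes p}\otimes\mathcal H(U)\big)^{hG}.$$

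Here $S$ runs over representatives of the $G$-orbits of nonempty proper subsets of $\{1,\dots,p\}$, chosen so that $1\notin S$. The first component of $g$ detects exactly the first summand, the second detects the middle ones, and both kill the last. So $\ker g^*$ is the cohomology of the last summand.

In the $I$-de Rham theory, $L=R\Gamma(\mathbf P^1,\Omega^1\{-1\}\otimes\Lambda)[-1]$. The last summand therefore comes from the subcomplex of forms of degree $p$ along $Z$. These forms vanish on the diagonal curve, so $f^*$ kills the summand.

In the prismatic theory, the equivariant power $x^{\otimes p}$ gives a class of degree $2p$ in the last summand. By the definition of Steenrod operations, the restriction of $x^{\otimes p}$ to the diagonal is

$$t\otimes P^0(x)\in H^{2p-2}(G,\mathbf F_p)\otimes H^2(L)$$

for a generator $t$. On the cohomology of a sheaf of commutative $\mathbf F_p$-algebras, $P^0=\operatorname{Fr}$ [9]. So this class is nonzero.

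It stays nonzero on $\mathbf P^1\times U/G$, because the composite

$$H^{2p-2}(G,\Lambda)\to H^{2p-2}(\mathcal H(U/G))\to H^{2p-2}(U/G,\mathcal O_{U/G}\otimes_A\Lambda)$$

is injective. Indeed, the complement of $U$ has codimension $4(p-1)$. Hence $H^i(U,\mathcal O_U\otimes_A\Lambda)$ vanishes for $0<i\le2p-2$, and for $i=0$ it is a polynomial ring containing $\Lambda$ as an equivariant summand. □

# 5 Frobenius structures

## 5.1 Recovering the whole crystal

We return to either situation (R) or (A), and assume that the envelopes $D$ are transversal. This holds, for instance, when $X$ is smooth over $A/I$ and $A$ is transversal. The prisms $D(k)$ are then transversal too.

A *Frobenius module of height at most $h$* over a prism is a finite projective module $M$ with a $\phi$-semilinear endomorphism $\Phi$ whose linearization $\phi^*M\to M$ has cokernel killed by $I^h$. An *$F$-crystal of height at most $h$* is a crystal of such modules.

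**Definition 5.1.1.** *$\operatorname{MIC}^{\phi,h}(X/Y/A)$ is the category of triples $(M,\Phi,\nabla)$, where $(M,\Phi)$ is a Frobenius module of height at most $h$ over $\mathcal D$, and $\nabla$ is an $I$-connection on $\widetilde M=M\otimes_{\mathcal D}\widetilde{\mathcal D}$ such that each $\widetilde M/p^m$ lies in $\operatorname{MIC}_m(X/Y/A)$ and*

$$\nabla\circ\Phi=(\Phi\otimes p\psi)\circ\nabla .$$

By Theorem 3.1.2, $\nabla$ amounts on each chart to a descent datum $\varepsilon\colon p_2^*\widetilde M\to p_1^*\widetilde M$ over $\widetilde D(1)$. Since $\ell\phi=p\psi\ell$, the displayed condition says that $\phi^*\widetilde M\to\widetilde M$ is horizontal. Equivalently, $\varepsilon$ commutes with $\Phi$. In particular, every $F$-crystal gives a triple.

**Theorem 5.1.2.** *Let $h\ge1$ and $j=\lfloor(h-1)/(p-1)\rfloor$.*

*(1) For every triple, $p^j\varepsilon$ is defined over $D(1)$.*

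*(2) The functor from $F$-crystals of height at most $h$ on $(X/A)_\Delta$ to $\operatorname{MIC}^{\phi,h}(X/Y/A)$ is fully faithful. It is an equivalence if $h\le p-1$.*

*Proof.* Work on a chart. Put $B=D(1)$ and $K=\widetilde B$, and let $J$ and $K^+$ be the ideals of the diagonal in these rings. We first show that

$$p^i\phi(K^+)\subseteq B+\xi^{p(i+1)}K^+\qquad(i\ge0).\tag{5.1.1}$$

Since $B=D\oplus J$, every element of $K^+$ is a sum $\sum g_n\lambda^n$ with $g_n\in J$ tending $p$-adically to zero. By Proposition 2.2.1(1) and Lemma 1.2.1,

$$\phi(J)\subseteq B\cap\xi K^+=\xi J .$$

Also $\phi(\lambda)=\delta(\xi)+\xi^p/p$. So every element of $\phi(K^+)$ has the form $\xi\sum g'_n(\xi^p/p)^n$, with $g'_n\in J$ tending to zero. After multiplication by $p^i$, the terms with $n\le i$ lie in $B$, and the sum of the others lies in $\xi^{p(i+1)}\lambda K^+$. This proves (5.1.1).

Let $N=\operatorname{Hom}_B(p_2^*M,p_1^*M)$, a finite projective $B$-module. By the height condition,

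$$\Psi(a)=\xi^h\,(p_1^*\Phi)\circ\phi^*(a)\circ(p_2^*\Phi)^{-1}$$

is a $\phi$-semilinear endomorphism of $N$, where $\Phi$ now denotes the linearization. The element $y=p^j\varepsilon$ of $N\otimes_BK$ satisfies $\Psi(y)=\xi^hy$. We claim that

$$y\in N+p^i(N\otimes_BK^+)\qquad\text{for all } i\ge j .$$

This holds for $i=j$, because $\varepsilon$ is the identity on the diagonal. Suppose that it holds for some $i\ge j$. By (5.1.1),

$$\xi^hy=a+\xi^{p(i+1)}b,\qquad a\in N,\quad b\in N\otimes_BK^+ .$$

The choice of $j$ gives $(p-1)(i+1)\ge h$, that is, $p(i+1)-h\ge i+1$. Lemma 1.2.1 shows that $a\in\xi^hN$ and allows us to cancel $\xi^h$. Hence $y\in N+\xi^{i+1}(N\otimes_BK^+)$. Since $\xi=p\lambda$, the claim follows for $i+1$. As $N$ is closed in $N\otimes_BK$, we obtain $y\in N$. This proves (1).

The maps $D(k)\to\widetilde D(k)$ are injective. For $k=1$ this shows that horizontal maps respect descent data over $D(1)$, which is full faithfulness. If $h\le p-1$, then $j=0$, so $\varepsilon$ is defined over $D(1)$. Injectivity for $k=0,2$ gives the unit and cocycle conditions, which make $\varepsilon$ invertible. Flat descent now produces the required $F$-crystal. □

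## 5.2 Sharpness

**Example 5.2.1.** Keep the notation of §0.3, take $X=\overline Y$, and fix $h\ge1$, with $j$ as above. Write $\log(q^p)=\xi\mu u$, where

$$u=\sum_{n\ge1}(-\xi\mu)^{n-1}/n .$$

This is a unit of $\widetilde A$. From $\phi(\mu)=\xi\mu$ and $\phi(\log q^p)=p\log q^p$ we get $\phi(u)=u/v$. Since $\mu^{p-1}\equiv\xi\pmod p$, the element

$$a=p^{-j}\mu^{h-1}u^{-1}$$

lies in $\widetilde A$, and $\phi(a)=\xi^{h-1}va$. Let $M$ be free over $P$ on $s_0,s_1$, and put

$$\Phi s_0=s_0,\quad\Phi s_1=\xi^hs_1,\qquad\nabla s_0=0,\quad\nabla s_1=as_0\otimes\xi^{-1}\otimes\frac{dx}{x}.$$

The connection is quasi-nilpotent, and it is compatible with $\Phi$ because $\phi(a)\,p\lambda v^{-1}=\xi^ha$. Its descent datum is

$$\varepsilon(s_1)=s_1+a\,\xi^{-1}\log(p_2x/p_1x)\,s_0 .$$

The identity of $P$ and the automorphism $x\mapsto q^px$ define a map of prisms $P(1)\to P$. It sends the coefficient of $s_0$ to $a\mu u=p^{-j}\mu^h$. Since $\mu^h\notin pP$, no smaller power of $p$ than $p^j$ makes $\varepsilon$ integral.

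Thus the exponent in Theorem 5.1.2(1) is optimal for every $h$. In this example the functor of Theorem 5.1.2(2) fails to be essentially surjective for every $h\ge p$.
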